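\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,tikz}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,citecolor=magenta,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\bM}{\mathbf M}
\newcommand{\tM}{\widetilde{\mathbf M}}
\newcommand{\BN}{\mathbf{BN}}
\newcommand{\rH}{\mathrm H}
\newcommand{\rT}{\mathrm T}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
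\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cok}{coker}

\title{Mukai's program for all moduli spaces on a K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,H)$ be a K3 surface of genus $g$ with $\Pic X=\ZZ H$, and let $C\in|mH|$. For $g>2$, $mg\geq 11$ and $mg\neq 12$, Cheng, Li and Wu showed that some Fourier--Mukai partner of $X$, possibly twisted, is a Brill--Noether locus of vector bundles on $C$. They obtained hyper-K\"ahler varieties of a given higher dimension when $g$ is large in terms of that dimension. We prove that for $g\geq 2$, $mg\geq 11$ and $mg\neq 12$, every hyper-K\"ahler variety birational to a smooth moduli space of sheaves on $X$ is isomorphic to a Brill--Noether locus on $C$. In particular, $X$ and all its Hilbert schemes of points are Brill--Noether loci on one curve, which may be reducible or non-reduced. The range of $(g,m)$ is optimal in every dimension. For arbitrary Picard number, we realise all these varieties as connected components of Brill--Noether loci when $m\geq 9$, and when $m\geq7$ if $|H|$ is base point free.
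\end{abstract}
\maketitle

\section{Introduction}
Write $\cF_g$ for the stack of primitively polarised K3 surfaces $(X,H)$ of genus $g$. Choosing a smooth curve $C\in|mH|$, whose genus is $g_m=m^2(g-1)+1$, gives a stack $\cP_{g,m}$ with two projections
\[
\cM_{g_m}\xleftarrow{\ \Psi\ }\cP_{g,m}\longrightarrow\cF_g .
\]
For $m=1$, the map $\Psi$ is generically finite exactly when $g=11$ or $g\geq13$, by Mukai \cite{Muk88} and Ciliberto--Lopez--Miranda \cite{CLM}. For $m>1$, its general fibres were described by Ciliberto and Dedieu \cite{CD1,CD2}.

Mukai's program \cite{Muk01} is to invert $\Psi$ by identifying a moduli space of bundles on $X$ with a Brill--Noether locus on $C$. For $m=1$ it was carried out by Mukai \cite{Muk96} in genus $11$, by Arbarello--Bruno--Sernesi \cite{ABS} in genera $g\equiv 3 \bmod 4$ from $11$ on, and by Feyzbakhsh \cite{Fey1,Fey2} for $g=11$ and all $g\geq 13$. Cheng, Li and Wu \cite[Theorem 1.1]{CLW} then treated irreducible curves in $|mH|$ for $g>2$, $mg\geq11$ and $mg\neq12$. In these results $X$ has Picard number one, and the moduli space is a specially chosen K3 surface.

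Brill--Noether loci that are hyper-K\"ahler of higher dimension were found by Feyzbakhsh \cite{Fey3}, for $g$ large in terms of the rank. By \cite[Theorem 1.2]{CLW}, one of dimension $2n+2$ exists once $g$ exceeds a bound $N(n)$, which grows with $n$. For a fixed curve, these theorems reach only finitely many dimensions. Here we fix the curve and obtain all the moduli spaces.

\subsection*{Main results}
Let $\bM(v)$ be the moduli space of $H$-Gieseker semistable sheaves with Mukai vector $v=(r,D,s)$. Let $\BN_C(v)$ be the Brill--Noether scheme of stable vector bundles on $C$ of rank $r$ and degree $D\cdot C$ with $h^0\geq r+s$. A \emph{curve} in $|mH|$ is any member of this linear system.

By a \emph{moduli variety} of $X$ we mean a smooth projective hyper-K\"ahler variety birational to a moduli space $\bM_L(w)$ of sheaves on $X$, where $w$ is primitive of positive rank, $w^2\geq0$, and the polarisation $L$ is $w$-generic. Examples are $X$, its Fourier--Mukai partners and the Hilbert schemes $X^{[n]}$. By \cite[Theorems 1.1 and 1.2]{BM}, the moduli variety $Y$ can equivalently be any positive-dimensional moduli space of stable objects with primitive Mukai vector, for a generic stability condition in Bridgeland's component.

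\begin{theorem}\label{main1}
Assume $\Pic X=\ZZ H$ and $g\geq2$, and let $Y$ be a moduli variety of $X$. There are infinitely many primitive Mukai vectors $v$ such that $\bM(v)\cong Y$ and
\[
\psi\colon\bM(v)\longrightarrow\BN_C(v),\qquad E\longmapsto E|_C,
\]
is an isomorphism of schemes for every curve $C\in|mH|$ and every $m$ with $mg\geq11$ and $mg\neq12$.
\end{theorem}

For $\dim Y=2$, this extends \cite[Theorem 1.1]{CLW} to $g=2$ and to all curves, and allows the partner $Y$ to be prescribed. For $\dim Y>2$, it shows that \cite[Theorem 1.2]{CLW} holds with $N(n)=12$ for all $n$. The range cannot be enlarged for any surface or in any dimension.

\begin{theorem}\label{main2}
Assume $\Pic X=\ZZ H$, and let $C\in|mH|$ be smooth, with $mg\leq10$ or $mg=12$. There is no primitive $v$ of positive rank with $v^2\geq0$ for which restriction defines an isomorphism $\bM(v)\to\BN_C(v)$.
\end{theorem}

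The arXiv version of \cite{CLW} expected the program to work whenever $g_m\geq11$. Of the pairs left open there, it therefore works exactly for $(2,m)$ with $m\geq7$. The main inputs for Theorem \ref{main2} are the fibre dimensions computed in \cite{Muk88,CD1,CD2}. Our last result drops the assumption on the Picard number.

\begin{theorem}\label{main3}
Let $(X,H)$ be any primitively polarised K3 surface and $Y$ a moduli variety of $X$. Put $m_0=7$ if $|H|$ is base point free, and $m_0=9$ otherwise. There are infinitely many primitive $v=(r,D,s)$ with $\bM(v)\cong Y$ such that, for every $m\geq m_0$ and every curve $C\in|mH|$, the scheme $\BN_C(v)$ is smooth and $\psi$ is an isomorphism onto a connected component. If $\Pic X\to\Pic C$ is injective, this component is the locus in $\BN_C(v)$ where the determinant is $\cO_C(D)$.
\end{theorem}

The bound $7$ is optimal, by Theorem \ref{main2} and its proof for $(g,m)=(2,6)$. We do not decide whether it also suffices when $|H|$ has base points.

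The proof has two parts. First, we attach to $v$ and $m$ a plane region with three vertices, and show that restriction is an isomorphism when the region contains no unexpected Mukai vector. The three vertices, the slope estimate behind Section \ref{sec:surj} and the Ext vanishing in Section \ref{sec:tangent} come from Feyzbakhsh's work \cite{Fey1,Fey3}. Criteria in terms of lattice points appear in \cite{CLW}. In place of wall-crossing and lengths of polygons, we apply linear inequalities to the kernel of the evaluation map, as constructed by Lazarsfeld \cite{Laz}. These inequalities remain sharp when the rank is large compared with $g$.

Second, we show that the criterion passes from one isotropic vector $v_0$ to all vectors of large rank with given square and given negative pairing with $v_0$. Isometries of the Mukai lattice move any $w$ to such a vector. They are a numerical counterpart of Yoshioka's Fourier--Mukai transforms of large twists \cite{Yos09}.

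\subsection*{Organization of this paper}
Section \ref{sec:prelim} recalls facts on moduli spaces, and Section \ref{sec:region} defines admissible vectors. Sections \ref{sec:res}--\ref{sec:tangent} show that restriction is an isomorphism for these vectors. Section \ref{sec:special} constructs them, and Section \ref{sec:proof} proves the three theorems.

\subsection*{Notation and conventions}
We work over $\mathbb C$. The Picard number of $X$ is arbitrary unless stated otherwise, and $d=g-1$, so that $H^2=2d$. Let $\Lambda=\ZZ\oplus\Pic X\oplus\ZZ$ be the algebraic Mukai lattice, with $(r,D,s)^2=D^2-2rs$. Put $\Lambda_H=\ZZ\oplus\ZZ H\oplus\ZZ$. Its complement $\Lambda_H^\perp\subset\Lambda$ is negative definite.

We write the orthogonal projection of $u=(r,D,s)$ to $\Lambda_H\otimes\QQ$ as
\[
\bar u=(r(u),c(u),s(u)),\qquad c(u)=D\cdot H/2d .
\]
Thus $\bar u=u$ in Picard number one. We put $u(j)=e^{jH}u$. A function of Mukai vectors is applied to a sheaf through its Mukai vector, and sheaves on $C$ are regarded as sheaves on $X$.

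\section{Moduli of sheaves on K3 surfaces}\label{sec:prelim}

The slope of a torsion-free sheaf $G$ is $\mu(G)=c(G)/r(G)$. The \emph{slopes} of $G$ are those of its Harder--Narasimhan (HN) factors, and $\mu^\pm(G)$ are the extreme ones. We write $G_{>a}$ for the step of the HN filtration formed by the factors of slope $>a$. The \emph{stable factors} of $G$ are the quotients of a refinement of this filtration whose quotients are torsion-free and $\mu$-stable. If $G'\subset G$, then $\mu^+(G')\leq\mu^+(G)$. If moreover the ranks agree, then $\mu^-(G')\leq\mu^-(G)$.

A $\mu$-stable sheaf has Mukai vector in
\[
\Lambda^+=\{u\in\Lambda\mid r(u)>0,\ u^2\geq-2\}.
\]
Put $Q(u)=\bar u^2/2=d\,c(u)^2-r(u)s(u)$, so that $Q(u)\geq u^2/2$. For $r(u)>0$, let
\[
\pi_u=\big(c(u)/r(u),\ s(u)/r(u)\big)\in\RR^2 .
\]
The \emph{height} of a point is $\hgt(x,y)=y-dx^2$. Twisting by $H$ translates the abscissa of $\pi_u$ by $1$ and preserves its height. We have
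\begin{equation}\label{eq:height}
\hgt(\pi_u)=-\frac{Q(u)}{r(u)^2}\leq\frac1{r(u)^2}\qquad\text{for }u\in\Lambda^+ .
\end{equation}

\subsection*{A Torelli criterion}
Let $Y$ be a moduli variety, birational to $\bM_L(w)$. By \cite{Muk87,OG,Yos01}, $\bM_L(w)$ is a hyper-K\"ahler variety of $K3^{[n]}$-type, where $2n=w^2+2$. Mukai's homomorphism identifies its lattice $\rH^2$, with its Hodge structure, with $w^\perp\subset\rH^*(X,\ZZ)$ if $w^2>0$, and with $w^\perp/\ZZ w$ if $w^2=0$. A birational map induces a parallel transport Hodge isometry, and we use one to identify $\rH^2(Y,\ZZ)$ with the same lattice. When $w^2>0$, we call a line in $w^\perp\cap\Lambda_\RR$ \emph{ample} if it meets the ample cone of $Y$. This is an open condition.

\begin{lemma}\label{lem:torelli}
Let $\gamma$ be a Hodge isometry of $\rH^*(X,\ZZ)$ such that $v=\gamma(w)$ has positive rank. Assume that all $\mu$-semistable sheaves of class $v$ are $\mu$-stable and locally free. If $w^2>0$, assume also that $\gamma^{-1}(\lambda_v)$ is ample, where
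\[
\lambda_v=\Lambda_{H,\RR}\cap v^\perp\cap(0,0,1)^\perp .
\]
Then $\bM(v)\cong Y$.
\end{lemma}

\begin{proof}
The space $\bM(v)$ is unchanged when $H$ is replaced by a nearby generic polarisation, so the facts above apply to it. If $w^2=0$, we conclude by the Torelli theorem for K3 surfaces.

Let $w^2>0$ and $v=(r,D,s)$. The line $\lambda_v$ is spanned by $(0,rH,D\cdot H)$. It contains the class of the line bundle that defines the morphism from $\bM(v)$ to the Donaldson--Uhlenbeck space. This morphism is injective on $\mu$-stable locally free sheaves (\cite{Li}, \cite[\S8.2]{HL}), so the line bundle is ample.

Hence one of $\pm\gamma$ restricts to a Hodge isometry $\rH^2(Y,\ZZ)\to\rH^2(\bM(v),\ZZ)$ that takes an ample class to an ample class. It preserves orientation and extends to the Mukai lattice, so it is a parallel transport operator \cite[Example 9.6 and Theorem 9.8]{Mar}. A parallel transport Hodge isometry that takes a K\"ahler class to a K\"ahler class is induced by an isomorphism \cite[Theorem 1.3]{Mar}.
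\end{proof}

\subsection*{Brill--Noether loci}
A pure one-dimensional sheaf $F$ on $C$ is stable if $\chi(F')/c(F')<\chi(F)/c(F)$ for all $0\neq F'\subsetneq F$. For integral $C$ this is slope stability. The locus $\BN_C(v)$ has its determinantal scheme structure inside the moduli space of stable bundles. At a point $F$ with $h^0(F)=r+s$,
\begin{equation}\label{eq:tangent}
T_F\BN_C(v)=\ker\big(\rH^1(C,F^\vee\otimes F)\to\Hom(\rH^0(F),\rH^1(F))\big).
\end{equation}

\section{The admissible regions}\label{sec:region}

Let $v=(r,D,s)\in\Lambda$ have projection $\bar v=(r,c,s)$ with $r,c,s>0$, and let $m\geq1$. Put
\[
v^*=(s,-D,r)=(r+s)v(\cO_X)-v,\qquad p_1=\pi_{v(-m)},\quad p_2=\pi_{v^*},\quad p_3=\pi_v .
\]
These points have abscissae $\mu_1=c/r-m$, $\mu_2=-c/s$ and $\mu_3=c/r$. The point $\pi_{\cO_X}=(0,1)$ lies inside the segment $p_2p_3$. We call $(v,m)$ \emph{convex} if $\mu_1<\mu_2$ and $p_2$ is strictly below the segment $p_1p_3$. In this case, let $\Omega(v,m)$ be the closed convex set of points with abscissa in $[\mu_1,\mu_3]$ lying on or above the broken line $p_1p_2p_3$.

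\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.8]
\fill[blue!12] (-3,3.6)--(-3,2.7)--(-0.7,0.147)--(2.6,2.028)--(2.6,3.6)--cycle;
\draw (-3,3.6)--(-3,2.7)--(-0.7,0.147)--(2.6,2.028)--(2.6,3.6);
\draw[dashed] (-3,2.7)--(2.6,2.028);
\draw[gray,domain=-3.4:3.4,smooth] plot (\x,{0.3*\x*\x}) node[right]{$y=dx^2$};
\fill (-3,2.7) circle (1.6pt) node[below left]{$p_1$};
\fill (-0.7,0.147) circle (1.6pt) node[below]{$p_2$};
\fill (2.6,2.028) circle (1.6pt) node[below right]{$p_3$};
\fill (0,0.546) circle (1.6pt) node[above]{$\pi_{\cO_X}$};
\end{tikzpicture}
\caption{The region $\Omega(v,m)$ when $Q(v)=0$.}
\end{figure}

\begin{definition}
The vector $v$ is \emph{$m$-admissible} if $(v,m)$ is convex and the following holds: every $u\in\Lambda^+\setminus\{v(\cO_X)\}$ with $r(u)\leq r+s+1$ and $\pi_u\in\Omega(v,m)$ has $\pi_u\in\{p_1,p_2,p_3\}$.
\end{definition}

For $i<j$, let $y=ax+b$ be the line $p_ip_j$, and define linear forms
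\[
\ell_{ij}(u)=s(u)-a\,c(u)-b\,r(u),\qquad \beta_i(u)=c(u)-\mu_i\,r(u).
\]
If $(v,m)$ is convex, then
\begin{equation}\label{eq:forms}
\ell_{12}=\ell_{13}+\kappa_1\beta_1,\qquad \ell_{23}=\ell_{13}-\kappa_3\beta_3,\qquad\text{with }\kappa_1,\kappa_3>0 .
\end{equation}
Indeed, $\ell_{12}-\ell_{13}$ and $\ell_{23}-\ell_{13}$ do not involve $s(u)$, and they vanish on $v(-m)$ and on $v$ respectively. The signs follow by evaluating on $v^*$, as $\ell_{13}(v^*)<0$.

\begin{lemma}\label{lem:ineq}
Let $v$ be $m$-admissible and $i<j$. Let $G$ be torsion-free of rank at most $r+s+1$, with all slopes in $[\mu_i,\mu_j]$. Then $\ell_{ij}(G)\leq0$. If equality holds, then $G$ and its stable factors are locally free, and each stable factor $G'$ has $\pi_{G'}\in\{p_i,p_j\}$, except that $G'\cong\cO_X$ is also possible when $(i,j)=(2,3)$.
\end{lemma}

\begin{proof}
By additivity we may assume that $G$ is $\mu$-stable. Then $u=v(G^{\vee\vee})\in\Lambda^+$, and
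\[
\ell_{ij}(G)=\ell_{ij}(u)-\operatorname{length}(G^{\vee\vee}/G).
\]
Suppose $\ell_{ij}(u)\geq0$. Then $\pi_u$ is on or above the segment $p_ip_j$, so it lies in $\Omega(v,m)$. The points $p_2$ and $\pi_{\cO_X}$ are strictly below $p_1p_3$. Admissibility therefore gives $\pi_u\in\{p_i,p_j\}$, or else $(i,j)=(2,3)$ and $u=v(\cO_X)$. In each case $\ell_{ij}(u)=0$, and the assertions follow.
\end{proof}

\begin{lemma}\label{lem:monotone}
Let $v$ be $m$-admissible, with $\mu_2-\mu_1>1$ and $|\hgt(p_1)|,|\hgt(p_2)|\leq\frac12$. Then $v$ is $m'$-admissible for all $m'\geq m$.
\end{lemma}

\begin{proof}
By induction, it is enough to treat $m'=m+1$. Let $\tau$ be the affine map of the plane induced by twisting by $-H$. The left edge of $\Omega(v,m+1)$ joins $\tau p_1$ to $p_2$. Its height at the abscissa $x$ is at least $d(x-\mu_1+1)(\mu_2-x)-\frac12$. This exceeds $\frac12$ at $x=\mu_1$ and at $x=\mu_2-1$. So $p_1$ and $\tau p_2$ are strictly below this edge, and in particular $(v,m+1)$ is convex.

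Let $\Omega'$ be the part of $\Omega(v,m)$ over $[\mu_1,\mu_2]$. The part of $\Omega(v,m+1)$ over $[\mu_1-1,\mu_2]$ is then contained in $(\Omega'\setminus\{p_1\})\cup\tau(\Omega'\setminus\{p_2\})$. If it contains $\pi_u$, with $u\in\Lambda^+$ and $r(u)\leq r+s+1$, then $m$-admissibility, applied to $u$ or $u(1)$, gives $\pi_u\in\{p_2,\tau p_1\}$. The part over $[\mu_2,\mu_3]$ is unchanged.
\end{proof}

\section{The restriction map to the Brill--Noether locus}\label{sec:res}

In Sections \ref{sec:res}--\ref{sec:tangent}, the vector $v$ is $m$-admissible and $C\in|mH|$ is any curve. Let $\tM(v)$ be the moduli space of $\mu$-stable sheaves $E$ with $\bar v(E)=\bar v$. It is smooth by \cite{Muk84}.

A pure sheaf $F$ on $C$ with $\bar v(F)=\bar v-\bar v(-m)$ has $c(F)=mr$ and $\ell_{13}(F)=0$. It is stable if and only if
\begin{equation}\label{eq:stable}
\ell_{13}(F')<0\qquad\text{for all }0\neq F'\subsetneq F .
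\end{equation}

\begin{theorem}\label{thm:res}
Let $E$ be $\mu$-semistable with $\bar v(E)=\bar v$.
\begin{enumerate}
\item[(i)] $E$ and its stable factors are locally free, and each stable factor projects to $p_3$.
\item[(ii)] $h^0(E)\geq r+s$, and $\rH^0(E)\to\rH^0(E|_C)$ is injective.
\item[(iii)] $E|_C$ is stable if and only if $E$ is $\mu$-stable.
\end{enumerate}
In particular, restriction defines a morphism $\psi\colon\tM(v)\to\BN_C(v)$.
\end{theorem}

\begin{proof}
Part (i) follows from Lemma \ref{lem:ineq}, since $\ell_{13}(E)=0$. As $\mu_1<0<\mu_3$, we have $\rH^2(E)=0$ and $\rH^0(E(-C))=0$. This gives (ii), because $\chi(E)=r+s$.

Let $E$ be $\mu$-stable. A subsheaf of $E|_C$ has the form $F'=E'/E(-C)$, with $E(-C)\subset E'\subset E$. The slopes of $E'$ lie in $[\mu_1,\mu_3]$, so $\ell_{13}(F')=\ell_{13}(E')\leq0$. If equality holds, the stable factors of $E'$ project to $p_1$ or $p_3$. If both points occurred, $E$ would have a subsheaf of slope $\mu_3$ and smaller rank. Hence $\bar v(E')$ is $\bar v(-m)$ or $\bar v$, which means that $F'=0$ or $F'=E|_C$. So \eqref{eq:stable} holds.

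If $E$ is not $\mu$-stable, then by (i) its first stable factor is a proper subbundle whose restriction violates \eqref{eq:stable}. This proves (iii). Finally, $\tM(v)$ is reduced, so the restriction morphism factors through the subscheme $\BN_C(v)$.
\end{proof}

\section{Surjectivity of the restriction map}\label{sec:surj}

\begin{theorem}\label{thm:surj}
Let $F\in\BN_C(v)$. Then $h^0(F)=r+s$, and there is an exact sequence of $\mu$-semistable vector bundles
\begin{equation}\label{eq:eval}
0\to M\to\rH^0(F)\otimes\cO_X\to E\to0,\qquad \bar v(M)=\overline{v^*},\quad\bar v(E)=\bar v,
\end{equation}
such that the evaluation map of $F$ induces an isomorphism $E|_C\cong F$.
\end{theorem}

\begin{proof}
Choose $V\subset\rH^0(F)$ of dimension $h=\min\{h^0(F),r+s+1\}$. Let $K$ and $I$ be the kernel and the image of $V\otimes\cO_X\to F$. Then $\rH^0(K)=0$ and $\mu^+(K)\leq0$. Every sheaf below has rank at most $h$, so the rank bound in Lemma \ref{lem:ineq} is satisfied.

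We use the following observation twice. Let $W\to F$ be a map of sheaves on $X$ with torsion-free kernel $J$, and let $T$ be the torsion subsheaf of $W$. Since the equation of $C$ annihilates $F$, multiplication by it gives
\begin{equation}\label{eq:mult}
(W/T)(-C)\hookrightarrow J,
\end{equation}
an inclusion of sheaves of the same rank.

\subsubsection*{Step 1} We show that $\mu^+(K)\leq\mu_2$. Put $K'=K_{>\mu_2}$ and $W=(V\otimes\cO_X)/K'$. The map $W\to F$ has kernel $K/K'$, which is torsion-free with slopes $\leq\mu_2$. Let $W'\subset W$ be the preimage of $(W/\mathrm{torsion})_{>\mu_3}$.

The sheaf $W/W'$ is torsion-free and globally generated, so its slopes lie in $[0,\mu_3]$. Hence $\ell_{23}(W/W')\leq0$.

Let $J=\ker(W'\to F)$. As a subsheaf of $K/K'$, it has slopes $\leq\mu_2$. By \eqref{eq:mult}, applied to $W'$, its slopes exceed $\mu_3-m=\mu_1$. Hence $\ell_{13}(J)\leq0$. Also $\ell_{13}(W'/J)\leq0$ by \eqref{eq:stable}, and $\beta_3(W')\geq0$ by the definition of $W'$. Now \eqref{eq:forms} gives $\ell_{23}(W')\leq\ell_{13}(W')\leq0$.

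Since $\ell_{23}(\cO_X)=0$, we obtain $\ell_{23}(K')=-\ell_{23}(W)\geq0$. The slopes of $K'$ lie in $(\mu_2,0]$, so by Lemma \ref{lem:ineq} all its stable factors are isomorphic to $\cO_X$. As $\rH^0(K)=0$, it follows that $K'=0$.

\subsubsection*{Step 2} We bound $h$. Put $M=K_{>\mu_1}$, and now let $W=(V\otimes\cO_X)/M$, so that
\[
0\to K/M\to W\to I\to0
\]
is exact. Let $T$ be the torsion subsheaf of $W$, and put $E=W/T$. We have four inequalities.
\begin{itemize}
\item $\ell_{12}(M)\leq0$, since the slopes of $M$ lie in $(\mu_1,\mu_2]$ by Step 1.
\item $\ell_{13}(T)\leq0$, since $T$ injects into $F$.
\item $\ell_{13}(E)\leq0$. Indeed, $E$ is globally generated and $E(-C)\subset K/M$ by \eqref{eq:mult}, so the slopes of $E$ lie in $[0,\mu_3]$.
\item $\beta_1(W)=\beta_1(K/M)+c(I)\leq mr$.
\end{itemize}
By \eqref{eq:forms}, they give
\[
h\,\ell_{12}(\cO_X)=\ell_{12}(M)+\ell_{13}(T)+\ell_{13}(E)+\kappa_1\beta_1(W)\leq\kappa_1mr .
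\]
On the other hand,
\[
(r+s)\,\ell_{12}(\cO_X)=\ell_{12}(v+v^*)=\ell_{12}(v)=\kappa_1\beta_1(v)=\kappa_1mr>0 .
\]
Therefore $h=r+s$, so $V=\rH^0(F)$, and all four inequalities are equalities.

\subsubsection*{Step 3} By Lemma \ref{lem:ineq}, the sheaves $M$ and $E$ are locally free, and their stable factors project to $p_2$ and to $p_3$ respectively. So they are $\mu$-semistable, with $\bar v(M)=a\overline{v^*}$ and $\bar v(E)=b\bar v$ for some $a,b\in\QQ$. Since $T$ has rank zero and $\ell_{13}(T)=0$, we also have $\bar v(T)=t(\bar v-\bar v(-m))$ for some $t\in\QQ$.

These three classes add up to $\bar v+\overline{v^*}$. The points $p_1,p_2,p_3$ are not collinear, so $a=b=1$ and $t=0$. Thus $T=0$, and we obtain \eqref{eq:eval} together with a surjection $E|_C\to I$.

The fourth equality gives $c(I)=mr=c(E|_C)$. The kernel of $E|_C\to I$ therefore has finite length, and it vanishes because $E|_C$ is pure. Finally $I=F$, since $E|_C$ and $F$ have the same Hilbert polynomial.
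\end{proof}

\begin{corollary}\label{cor:bij}
The morphism $\psi\colon\tM(v)\to\BN_C(v)$ is bijective.
\end{corollary}

\begin{proof}
Given $F$, the bundle $E$ in \eqref{eq:eval} is $\mu$-stable by Theorem \ref{thm:res}(iii), so $\psi$ is surjective. Suppose that $E'\in\tM(v)$ also restricts to $F$. Then $\rH^0(E')=\rH^0(F)$ by Theorems \ref{thm:res}(ii) and \ref{thm:surj}. The evaluation map of $E'$ sends $M$ into $E'(-C)$, and $\Hom(M,E'(-C))=0$ because $\mu_2>\mu_1$. We get a map $E\to E'$ that is surjective along $C$. Its determinant is a non-zero section of a line bundle of degree zero, so the map is an isomorphism.
\end{proof}

\section{Bijectivity of the tangent map}\label{sec:tangent}

\begin{theorem}\label{thm:iso}
If $v$ is $m$-admissible, then $\psi\colon\tM(v)\to\BN_C(v)$ is an isomorphism of schemes for every curve $C\in|mH|$.
\end{theorem}

\begin{proof}
Let $E\in\tM(v)$, $F=E|_C$ and $V=\rH^0(E)=\rH^0(F)$, and let $M$ be as in \eqref{eq:eval}. We first show that $\Ext^1(M,E(-C))=0$. Consider an extension
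\[
0\to E(-C)\to G\to M\to0 .
\]
The sheaf $G$ has rank $r+s$ and slopes in $[\mu_1,\mu_2]$, and $\ell_{12}(G)=0$. By Lemma \ref{lem:ineq}, its stable factors project to $p_1$ or $p_2$. Since $\bar v(-m)$ and $\overline{v^*}$ are linearly independent, $M'=G_{>\mu_1}$ is $\mu$-semistable with $\bar v(M')=\overline{v^*}$.

The map $M'\to M$ is a map of $\mu$-semistable sheaves of slope $\mu_2$. A non-zero kernel would have slope $\mu_2$, which is impossible for a subsheaf of $E(-C)$. So the map is injective. It is an isomorphism because the Hilbert polynomials agree, and the extension splits.

As $\Hom(M,E(-C))=0$ too, restriction gives $\Hom(M,E)\cong\Hom(M,F)$. We have $\rH^1(E)=0$, since $h^0(E)=\chi(E)$ and $\rH^2(E)=0$. Applying $\Hom(-,E)$ and $\Hom(-,F)$ to \eqref{eq:eval}, and using \eqref{eq:tangent}, we find
\begin{align*}
T_E\tM(v)&=\cok\big(V^\vee\otimes\rH^0(E)\to\Hom(M,E)\big),\\
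T_F\BN_C(v)&=\cok\big(V^\vee\otimes\rH^0(F)\to\Hom(M,F)\big).
\end{align*}
These identifications are compatible with restriction, so $\mathrm d\psi$ is bijective.

Since $\psi$ is injective and $\tM(v)$ is smooth,
\[
\dim_F\BN_C(v)\geq\dim_E\tM(v)=\dim T_F\BN_C(v).
\]
Hence $\BN_C(v)$ is smooth. So $\psi$ is \'etale and bijective, and therefore an isomorphism.
\end{proof}

\section{Admissibility for special Mukai vectors}\label{sec:special}

Let $\mu_0>0$ be rational, with $d\mu_0(m-\mu_0)>1$, and let $v_0\in\Lambda_H$ be a positive multiple of $(1,\mu_0H,d\mu_0^2)$. The three points attached to $(v_0,m)$ have height zero and abscissae
\[
\mu_1=\mu_0-m\ <\ \mu_2=-\frac1{d\mu_0}\ <\ \mu_3=\mu_0 .
\]
So $(v_0,m)$ is convex. For $x\in[\mu_i,\mu_{i+1}]$, the lower boundary of $\Omega(v_0,m)$ has height
\begin{equation}\label{eq:phi}
\varphi(x)=d(x-\mu_i)(\mu_{i+1}-x).
\end{equation}

\begin{definition}
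The slope $\mu_0$ is \emph{$m$-good} if $d\mu_0(m-\mu_0)>1$ and $v(\cO_X)$ is the only $u\in\Lambda^+$ with $Q(u)<0$ and $\pi_u\in\Omega(v_0,m)$.
\end{definition}

\subsection*{Vectors of large rank} One good slope produces admissible vectors of every square.

\begin{theorem}\label{thm:perturb}
Let $\mu_0$ be $m$-good. Let $(v_n)$ be a sequence in $\Lambda$ such that $Q(v_n)$ is constant, $\pair{v_n}{v_0}$ is a negative constant, and $r(v_n)\to+\infty$. Then $\pi_{v_n}\to\pi_{v_0}$, and $v_n$ is $m$-admissible for $n\gg0$.
\end{theorem}

\begin{proof}
Consider the linear forms
\[
A(u)=s(u)-2d\mu_0c(u)+d\mu_0^2r(u)=-\frac{\pair u{v_0}}{r(v_0)},\qquad B(u)=c(u)-\mu_0r(u).
\]
Their values on $\Lambda$ are rational with bounded denominators, and $Q(u)=dB(u)^2-A(u)r(u)$. We use $t=B(u)/r(u)$ and $z=A(u)/r(u)$ as affine coordinates of $\pi_u$. In these coordinates $\pi_{v_0}$ is the origin and $\hgt=z-dt^2$.

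Write $r,A,B,t,z$ for the values at $v_n$. Then $A$ is a positive constant and $dB^2=Ar+O(1)$. Hence $|B|\to\infty$ and $(t,z)\to0$. It follows that $p_i(v_n)\to p_i(v_0)$ for each $i$. For large $n$, the entries of $\bar v_n$ are therefore positive and $(v_n,m)$ is convex.

Suppose that the theorem fails. After passing to a subsequence, there are $u_n\in\Lambda^+\setminus\{v(\cO_X)\}$ of rank $O(r)$ such that $\pi_{u_n}$ lies in $\Omega(v_n,m)$ and is not a vertex. By \eqref{eq:height} these points are bounded, so we may assume that they converge to some $p\in\Omega(v_0,m)$.

\subsubsection*{Step 1} The limit $p$ is a vertex. Otherwise $\hgt(p)>0$, and \eqref{eq:height} bounds the ranks of the $u_n$. The points $\pi_{u_n}$ then lie in a discrete set, so $\pi_{u_n}=p$ and $Q(u_n)<0$ for large $n$. This contradicts the goodness of $\mu_0$.

\subsubsection*{Step 2} We move this vertex to $\pi_{v_0}$. Say $p=p_i(v_0)$. We may assume that the directions of the non-zero vectors $\pi_{u_n}-p_i(v_n)$ converge. The limit lies in the cone spanned by the two edges of $\Omega(v_0,m)$ at $p$. These edges are chords of the parabola $\hgt=0$ or upward vertical rays. So the derivative of $\hgt$ at $p$ in the limit direction is positive.

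Put $u_n'=u_n(m)$, $u_n^*$ or $u_n$, according as $i=1$, $2$ or $3$. This isometry of $\Lambda$ preserves $Q$. It induces a projective transformation of the plane that is a diffeomorphism near $p$, sends $p_i(v_n)$ to $\pi_{v_n}$, and multiplies $\hgt$ by a positive function. The ratio $r(u_n')/r(u_n)$ has a positive limit.

Write $r',A',B',t',z'$ for the values at $u_n'$. For large $n$ we have $u_n'\in\Lambda^+$ and $r'=O(r)$, and $(t',z')\to0$. The differential of $\hgt$ at the origin is the differential of $z$. So there is $\epsilon>0$ such that, for large $n$,
\begin{equation}\label{eq:cone}
z'-z>0\qquad\text{and}\qquad z'-z\geq\epsilon|t'-t| .
\end{equation}

\subsubsection*{Step 3} We use integrality. By \eqref{eq:height} and $r'=O(r)$,
\[
z'-z\leq d\,|t'+t|\,|t'-t|+\frac1{r'^2}+\frac{Q(v_n)}{r^2}=d\,|t'+t|\,|t'-t|+O(r'^{-2}).
\]
As $t'+t\to0$, this and \eqref{eq:cone} give
\begin{equation}\label{eq:close}
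z'-z=O(r'^{-2}),\qquad t'-t=O(r'^{-2}).
\end{equation}
The number $A'=r'z'$ is positive, so it is bounded below by a positive constant. Since $z'\to0$, we get $r'\to\infty$. By \eqref{eq:close}, $A'=Ar'/r+O(1/r')$, and hence $r=O(r')$. Using \eqref{eq:close} again,
\[
A'B-AB'=rr'\big((z'-z)t-(t'-t)z\big)=O(|t|+z)\longrightarrow0 .
\]
The left side has bounded denominator, so it vanishes for large $n$. Then \eqref{eq:cone} gives
\[
(z'-z)|t|=|t'-t|\,z\leq\epsilon^{-1}(z'-z)z .
\]
Thus $|B|\leq A/\epsilon$, which contradicts $|B|\to\infty$.
\end{proof}

\subsection*{Numerical criteria} It remains to find good slopes. The first criterion concerns the vectors $(g-1,kH,k^2)$, which are also used in \cite[\S6]{CLW}.

\begin{proposition}\label{prop:good1}
Assume $\Pic X=\ZZ H$. Let $k,\tilde k$ be positive integers with $k+\tilde k=md$ and
\begin{equation}\label{eq:num}
d\nmid k,\qquad k\nmid g,\qquad\tilde k\nmid g,\qquad k\tilde k\geq2g,\qquad(k-1)(\tilde k-1)>g .
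\end{equation}
Then $\mu_0=k/d$ is $m$-good.
\end{proposition}

\begin{proof}
Here $\mu_1=-\tilde k/d<\mu_2=-1/k$. Let $u=(r,cH,s)\in\Lambda^+$ have $Q(u)<0$ and $\pi_u\in\Omega(v_0,m)$. Then $rs=dc^2+1$ and $r^2\varphi(c/r)\leq1$. Note that $r$ is prime to $dc$. So $c/r\in\{\mu_1,\mu_3\}$ would force $r=1$ and $d\mid k$. Likewise $c/r=\mu_2$ would force $(r,c)=(k,-1)$ and $k\mid g$. Both are excluded.

If $\mu_2<c/r<\mu_3$, the inequality reads $(kc+r)(kr-dc)\leq k$, with both factors positive integers. The first factor exceeds $k$ if $c>0$, and the second does if $c<0$. Hence $c=0$ and $u=v(\cO_X)$.

If $\mu_1<c/r<\mu_2$, put $a=-c$. The positive integers $x=\tilde kr-da$ and $y=ka-r$ satisfy $xy\leq k$. Therefore
\[
(k\tilde k-d)\,a=x+\tilde ky\leq1+\tilde kxy\leq1+k\tilde k .
\]
As $k\tilde k\geq2d+2$, this gives $a=1$. Thus $rs=g$, $x=r(\tilde k-s)+1$ and $y=k-r$, and $xy\leq k$ becomes $(\tilde k-s)(k-r)\leq1$. Both factors are positive, because $x,y\geq1$ and $\tilde k\nmid g$. So $g=(k-1)(\tilde k-1)$, contrary to \eqref{eq:num}.
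\end{proof}

\begin{proposition}\label{prop:good2}
Let $X$ have any Picard number. Let $k=4$, or let $k=3$ and assume that $|H|$ is base point free. Then $\mu_0=k-\frac1{kd}$ is $m$-good for all $m\geq2k+1$.
\end{proposition}

\begin{proof}
Put $q=k^2d-1\geq8$. Then $\mu_2=-k/q$, and
\[
\mu_3-\mu_2=k+\frac1{kdq}>k,\qquad\mu_2-\mu_1=m-k-\frac1{kdq}>k,\qquad\frac1k<\frac{dk}q\leq\frac38 .
\]
Let $u\in\Lambda^+$ have $\bar u=(r,c,s)$, $Q(u)<0$ and $\pi_u\in\Omega(v_0,m)$. Put $\Delta=rs-dc^2$. Then $0<\Delta\leq1$ and $r^2\varphi(c/r)\leq\Delta$.

\subsubsection*{Case $r=1$} Since $2dc\in\ZZ$, we have $c\in[k-m,-\frac1{2d}]\cup[0,k-\frac1{2d}]$. From \eqref{eq:phi},
\[
\varphi(k-m)=\tfrac1k\big(m-k-\tfrac kq\big)>1,\qquad\varphi\big(-\tfrac1d\big)>\tfrac58\cdot3,\qquad\varphi(0)=1,\qquad\varphi\big(k-\tfrac1d\big)>\tfrac23\cdot2 .
\]
By concavity on each interval, $c\in\{0,-\frac1{2d},k-\frac1{2d}\}$. If $c=0$, then $u=(1,D,1)$ with $D\cdot H=0$ and $D^2\geq0$, so $u=v(\cO_X)$.

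In the other two cases $\Delta=1-\frac1{4d}$, and a twist of $u$ is $(1,-D,1)$ with $D\cdot H=1$ and $D^2=0$. Then $|D|$ contains an integral curve of arithmetic genus one on which $H$ has degree one. So $|H|$ has a base point, and $k=4$. But then
\[
\varphi\big(4-\tfrac1{2d}\big)>1-\tfrac1{8d}>\Delta,\qquad\varphi\big(-\tfrac1{2d}\big)\geq\big(\tfrac12-\tfrac4{15}\big)\cdot\tfrac{19}4>1,
\]
a contradiction.

\subsubsection*{Case $r\geq2$} Let $\delta$ be the distance from $c/r$ to the nearest $\mu_i$. Then $d\delta k/2\leq r^{-2}$, so $\delta\leq\frac16$. It follows that $d\delta(k-\frac16)\leq r^{-2}$, and hence $2d\delta<\frac3{4r^2}$.

Modulo $\ZZ$, each $\mu_i$ equals $-\lambda/2d$, with $\lambda=2/k$ or $\lambda=2dk/q$. In both cases $\lambda\leq\frac34$ and $\lambda^2/4d\leq(q+1)/q^2<1/(q-1)$. Twisting $u$ changes neither $r$ nor $\Delta$. After a twist, the integer $e=2dc$ satisfies
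\begin{equation}\label{eq:approx}
|e+\lambda r|<\frac3{4r}.
\end{equation}
Thus $e^2<\lambda^2r^2+\frac43$. Since $0<\Delta\leq1$, we have $s\geq1$ and
\[
r-1\leq\frac{e^2}{4d}<\frac{r^2}{q-1}+\frac13 .
\]
So $r^2-(q-1)(r-\frac43)>0$. This convex function of $r$ is negative at $r=2$ and at $r=q-3$. Hence $r\geq q-2\geq\frac34q$, and \eqref{eq:approx} gives $|e+\lambda r|<1/q$. The denominator of $\lambda$ is at most $q$, so $e=-\lambda r$.

If $\lambda=2/k$, then $k\mid2r$ and $(q+1)\Delta=r\big((q+1)s-r\big)$. The two factors are positive integers with sum at least $q+1\geq9$ and product at most $q+1$. One of them, necessarily the second, is therefore $1$. Then $r\equiv-1\bmod k$, so $k\mid2$, which is false.

If $\lambda=2dk/q$, then $j=2r/q$ is an integer, and $4\Delta=j\big(2qs-(q+1)j\big)$. The two factors are positive integers whose sum is divisible by $q$. Hence $4\Delta\geq q-1>4$, again a contradiction.
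\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

For $e,a\in\Lambda$ with $e^2=\pair ea=0$, the Eichler transvection
\[
\rT_{e,a}(x)=x+\pair xe\,a-\pair xa\,e-\tfrac12a^2\pair xe\,e
\]
is a Hodge isometry of $\rH^*(X,\ZZ)$. It fixes $e$, and its inverse is $\rT_{e,-a}$.

\begin{proposition}\label{prop:realise}
Let $Y$ be a moduli variety of $X$. Suppose that some slope $\mu_0$ is both $m_0$-good and $(m_0+1)$-good. Then there are infinitely many primitive $v$ such that $v$ is $m$-admissible for all $m\geq m_0$, every sheaf in $\bM(v)$ is $\mu$-stable, and $\bM(v)\cong Y$.
\end{proposition}

\begin{proof}
Let $Y$ be birational to $\bM_L(w)$. Put $\Pi=\Lambda_{H,\RR}\cap v_0^\perp$. This plane is positive semidefinite, with radical $\RR v_0$. We apply three transvections to $w$.

\subsubsection*{Step 1} We find a Hodge isometry $\gamma$ such that $w_1=\gamma(w)$ satisfies
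\begin{equation}\label{eq:position}
\pair{w_1}{v_0}<0,\qquad\text{and }\gamma^{-1}(\Pi\cap w_1^\perp)\text{ is an ample line if }w^2>0 .
\end{equation}

Suppose first that $w^2>0$. The orthogonal complement in $\Lambda_\RR$ of an ample class has exactly one positive direction and contains $w$. So it contains an isotropic vector not orthogonal to $w$. Rational isotropic lines are dense among real ones. We can thus choose an isotropic $e\in\Lambda$ and a real ample class $\omega$ with
\[
\pair ew\neq0,\qquad\pair e{v_0}\neq0,\qquad\pair e\omega=0 .
\]
Let $h$ span $\Pi\cap e^\perp$, scaled so that $h^2=\omega^2$ and $\pair h\omega\geq0$. For $a\in e^\perp$, the formula for $\rT$ gives, as $j\to\infty$,
\begin{align*}
j^{-2}\,\rT_{e,ja}(v_0)&\longrightarrow-\tfrac12a^2\pair e{v_0}\,e,\\
j^{-2}\,\rT_{e,ja}(v_0)\wedge\rT_{e,ja}(h)&\longrightarrow\pair e{v_0}\ e\wedge\big(\pair ha\,a-\tfrac12a^2h\big).
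\end{align*}
For $a=h+\omega$ we have $a^2=2\pair ha>0$, and the second limit is a non-zero multiple of $e\wedge\omega$. The plane spanned by $e$ and $\omega$ meets $w^\perp$ in the ample line $\RR\omega$.

Take a rational $a\in e^\perp$ close to $h+\omega$, and then a large $j$ with $ja\in\Lambda$. Then $\rT_{e,ja}(v_0)\notin w^\perp$, and $\rT_{e,ja}(\Pi)\cap w^\perp$ is an ample line. So one of $\pm\rT_{e,ja}^{-1}$ satisfies \eqref{eq:position}.

If $w^2=0$, only the first limit is needed. We take any isotropic $e$ orthogonal to neither $w$ nor $v_0$, and any $a\in e^\perp\cap\Lambda$ with $a^2>0$.

\subsubsection*{Step 2} A \emph{splitting} of a vector $x$ is a decomposition $x=\sum u_i$ in $\Lambda$, with at least two terms, such that $u_i^2\geq-2$ and $\bar u_i\in\QQ_{>0}\bar x$. We arrange that $w_1$ has no splitting. In Picard number one this is automatic, because $w_1$ is primitive.

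In general, consider all decompositions $w_1=\sum u_i$ in $\Lambda$, with at least two terms, such that
\begin{equation}\label{eq:decomp}
u_i^2\geq-2,\qquad u_i=\lambda_iw_1+b_iv_0+\eta_i,\qquad\lambda_i\in\QQ_{>0},\quad b_i\in\QQ,\quad\eta_i\in\Lambda_H^\perp\otimes\QQ .
\end{equation}
Pairing with $v_0$ shows that $\sum\lambda_i=1$ and $\lambda_i\pair{w_1}{v_0}\in\ZZ$. So there are finitely many possibilities for $(\lambda_i)$, and $\sum b_i=0$, $\sum\eta_i=0$. Moreover
\[
-2/\lambda_i\leq u_i^2/\lambda_i=\lambda_iw_1^2+2b_i\pair{w_1}{v_0}+2\pair{w_1}{\eta_i}+\eta_i^2/\lambda_i .
\]
Summing over $i$ bounds the $\eta_i$, since $\Lambda_H^\perp$ is negative definite. Each inequality then bounds $b_i$ from above, and $\sum b_i=0$ bounds it from below. Hence there are finitely many such decompositions.

As $w_1$ is primitive, we always have $(b_i,\eta_i)\neq(0,0)$. We can therefore choose $\xi\in\Lambda_H^\perp$ with $\pair{\eta_i}\xi\neq b_i$ for every term of every decomposition. Then $\rT_{v_0,\xi}(w_1)$ has no splitting, since $\rT_{v_0,-\xi}$ would take one to a decomposition \eqref{eq:decomp} with $b_i=\pair{\eta_i}\xi$. The map $\rT_{v_0,\xi}$ fixes $\Pi$ pointwise. So we may replace $\gamma$ by $\rT_{v_0,\xi}\gamma$, and \eqref{eq:position} still holds.

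\subsubsection*{Step 3} Choose $h_0\in\Pi\cap\Lambda_H$ with $h_0^2>0$. For $n\geq1$, put $\rT_n=\rT_{v_0,nh_0}$ and $v_n=\rT_n(w_1)$. The isometry $\rT_n$ preserves $\Lambda_H$, and fixes $v_0$ and $\Lambda_H^\perp$. Hence $Q(v_n)$ and $\pair{v_n}{v_0}$ are constant, and $v_n$ has no splitting. Also
\[
r(v_n)=-\tfrac12n^2h_0^2\pair{w_1}{v_0}\,r(v_0)+O(n)\longrightarrow+\infty .
\]
By Theorem \ref{thm:perturb}, $v_n$ is $m_0$- and $(m_0+1)$-admissible for large $n$, and the heights of its vertices tend to zero. Lemma \ref{lem:monotone}, applied with $m=m_0+1$, shows that $v_n$ is then $m$-admissible for all $m\geq m_0$.

By Theorem \ref{thm:res}(i), a $\mu$-semistable sheaf of class $v_n$ is locally free. It is $\mu$-stable, as otherwise its stable factors would give a splitting. Finally, the line spanned by $\rT_n^{-1}(0,0,1)$ tends to $\RR v_0$. Since $\pair{w_1}{v_0}\neq0$, it follows that
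\[
\rT_n^{-1}(\lambda_{v_n})=\Lambda_{H,\RR}\cap w_1^\perp\cap\big(\rT_n^{-1}(0,0,1)\big)^\perp\longrightarrow\Pi\cap w_1^\perp .
\]
By \eqref{eq:position}, Lemma \ref{lem:torelli} applies to $\rT_n\gamma$ for large $n$, and gives $\bM(v_n)\cong Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For fixed $g$, the conditions $mg\geq11$ and $mg\neq12$ amount to $m\geq m_0$, where $m_0=7$ for $g=2$ and $m_0$ is given in Table \ref{tab} for $g>2$.

\begin{table}[ht]
\renewcommand\arraystretch{1.25}
\centering
\begin{tabular}{|c|c|c|c|}
\hline
$g$&$m_0$&$k$&$\tilde k=m_0d-k$\\\hline
$3$&$5$&$5$&$5$\\\hline
$4$&$4$&$5$&$7$\\\hline
$5$&$3$&$3$&$9$\\\hline
$6$&$3$&$4$&$11$\\\hline
$7,8,9,10,12$&$2$&$g-3$&$g+1$\\\hline
odd, $\geq11$&$1$&$(g-1)/2$&$(g-1)/2$\\\hline
even, $\geq14$&$1$&$g/2-2$&$g/2+1$\\\hline
\end{tabular}
\medskip
\caption{Good slopes $\mu_0=k/d$}\label{tab}
\end{table}

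Each row satisfies \eqref{eq:num}. Passing from $m_0$ to $m_0+1$ replaces $\tilde k$ by $\tilde k+d>g$, and \eqref{eq:num} still holds. By Proposition \ref{prop:good1}, the slope $k/d$ is $m_0$- and $(m_0+1)$-good. For $g=2$, the system $|H|$ is base point free, and Proposition \ref{prop:good2} provides the slope $8/3$.

Take $v$ as in Proposition \ref{prop:realise}. Since the Picard number is one, $\tM(v)=\bM(v)\cong Y$, and Theorem \ref{thm:iso} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We use two known results.
\begin{enumerate}
\item[(a)] If $mg\leq10$ or $mg=12$, the general fibre of $\Psi\colon\cP_{g,m}\to\cM_{g_m}$ has positive dimension. For $g_m\leq10$ this holds because $19+g_m>3g_m-3$. For $(g,m)=(12,1)$ it is due to Mukai \cite{Muk88}. The remaining pairs are
\[
(2,4),\ (2,5),\ (2,6),\ (3,3),\ (3,4),\ (4,2),\ (4,3),\ (5,2),\ (6,2),
\]
with fibre dimensions $6,3,1,4,1,6,1,3,1$ by \cite{CD1,CD2}. As $\cP_{g,m}$ is irreducible, every component of every fibre has positive dimension.
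\item[(b)] For a fixed K3 surface and an ample, base point free system $|mH|$, the map $|mH|\dashrightarrow\cM_{g_m}$ is generically finite onto its image. This is \cite[Corollary 2]{Bak}, which builds on \cite{DH}.
\end{enumerate}

Suppose that restriction defines an isomorphism for $v=(r,cH,s)$. Then all sheaves in $\bM(v)$ are locally free along $C$. This forces $r\geq2$, since in rank one $\bM(v)$ contains twisted ideal sheaves of subschemes meeting $C$.

If $c\leq0$ or $c\geq mr$, every stable bundle on $C$ of the given rank and degree has $h^0=0$ or $h^1=0$ respectively. Then $\BN_C(v)$ is empty or is the whole moduli space of stable bundles, which is connected and on which the determinant varies. Both are impossible. So $0<c<mr$.

Let $(S,0)$ be a connected \'etale neighbourhood of $(X,H,C)$ in $\cP_{g,m}$, with fibres $(X_t,H_t,C_t)$. Let $\mathfrak M\to S$ be the relative moduli space of semistable sheaves with Mukai vector $(r,cH_t,s)$. It is projective over $S$. After shrinking $S$, all its sheaves are stable and restrict to stable bundles on the curves $C_t$, and $\mathfrak M$ is smooth over $S$ (cf.\ \cite[\S6.2]{HL}). Since $0<c<mr$, these restrictions have $h^0\geq r+s$, as in Theorem \ref{thm:res}(ii). We obtain an $S$-morphism from $\mathfrak M$ to the relative Brill--Noether scheme.

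This morphism is \'etale on the fibre over $0$, and $\mathfrak M$ is flat and proper over $S$. By the fibrewise criterion, it is \'etale after shrinking $S$ again. Each fibre $\mathfrak M_t$ is thus a finite \'etale cover of a connected component of $\BN_{C_t}(v)$. Being a deformation of $\bM(v)$, it is simply connected, so it is the universal cover. Hence $C_t$ determines $\mathfrak M_t$ up to finitely many choices.

Mukai's homomorphism identifies the rational transcendental Hodge structures of $\mathfrak M_t$ and $X_t$, with their forms. By the Torelli theorem, $C_t$ therefore determines $(X_t,H_t)$ up to countably many choices. It follows that $(X_t,H_t)$ is constant on each irreducible component of each fibre of $S\to\cM_{g_m}$. By (a), the map $|mH|\dashrightarrow\cM_{g_m}$ then has positive-dimensional fibres near $C$. This contradicts (b).
\end{proof}

The same proof excludes an isomorphism of $\bM(v)$ onto a connected component of $\BN_C(v)$.

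\begin{proof}[Proof of Theorem \ref{main3}]
Use Proposition \ref{prop:good2}, with $k=3$ if $|H|$ is base point free and $k=4$ otherwise, and take $v$ as in Proposition \ref{prop:realise}. By Theorem \ref{thm:iso}, $\BN_C(v)$ is isomorphic to the smooth scheme $\tM(v)$. The connected variety $\bM(v)\cong Y$ is the open and closed locus in $\tM(v)$ where the determinant is $\cO_X(D)$. If $\Pic X\to\Pic C$ is injective, this condition can be tested on $C$.
\end{proof}

\end{document}
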